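# Conformal bootstrap for CLE: from the imaginary DOZZ formula to N-point functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ang, Cai, Sun and Wu proved that the three-point nesting function of the conformal loop ensemble, and the three-point connectivity of critical percolation, are given by the imaginary DOZZ formula. We extend the first result to any number of points separated by a nested chain of loops, for every $\kappa\in(8/3,8)$. We extend the second to the four-point connectivity in which two pairs of points lie in two different clusters. In each case we express all moments of the correlation function, in elliptic coordinates, as absolutely convergent series of imaginary DOZZ constants and coefficients of Virasoro conformal blocks. These moments determine the function.

## 1. Results

### 1.1 Previous work

Let $\Gamma$ be the nested whole-plane $\mathrm{CLE}_\kappa$, $\kappa\in(8/3,8)$, viewed on the Riemann sphere. A loop *separates* two points if its winding numbers around them differ. Given $z_1,\dots,z_N$, let $\eta_i$ be the outermost loop separating $z_i$ from all the other points. Let $R_i$ be the conformal radius at $z_i$ of the component of $\hat{\mathbb C}\setminus\eta_i$ containing $z_i$. At $\infty$ we always use the coordinate $1/z$. Put

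$$\beta=\frac2{\sqrt\kappa},\quad c=1-6(\beta-\beta^{-1})^2,\quad P(h)=\sqrt{h+\tfrac{1-c}{24}},\quad \Delta_*=\frac{(8-\kappa)(3\kappa-8)}{64\kappa}.$$

The factor $R_i^{-2h}$ is the continuum form of giving weight $2\cos(2\pi\beta P(h))$ to each loop around $z_i$ alone [1, Lemma 8.1].

For the points $(0,1,\infty)$, set $C(h_1,h_2,h_3)=\mathbb E\prod_iR_i^{-2h_i}$ and $C_2(h)=C(h,h,0)$. Ang, Cai, Sun and Wu [1, Theorems 1.5 and 8.3] computed $C$ for $h_i<\Delta_*$. With $P_i=P(h_i)$, their formula reads

$$C(h_1,h_2,h_3)=\omega(h_1,h_2,h_3)\prod_iC_2(h_i)^{1/2},\tag{1}$$

$$\omega\propto\frac{\prod_{\pm,\pm}\Upsilon_\beta\big(\frac{\beta+\beta^{-1}}2+P_1\pm P_2\pm P_3\big)}{\prod_i\sqrt{\Upsilon_\beta(\beta+2P_i)\Upsilon_\beta(\beta-2P_i)}},\qquad C_2\propto\frac{\sin(2\pi\beta P)}{\cos^2(2\pi\beta P)\sin(2\pi P/\beta)}.$$

The constants are fixed by $\omega(0,0,0)=C_2(0)=1$, and $\omega$ is the imaginary DOZZ formula. They also proved the Delfino–Viti conjecture: the normalized three-point connectivity of percolation is $\sqrt2\,\omega(\Delta_*,\Delta_*,\Delta_*)$ at $\kappa=6$.

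Later rigorous work treats other three-point constants [7], boundary four-point functions [22], two-point functions in a domain at $\kappa=4$ [23], and direct SLE routes to such formulas [15].

The physics literature goes further. It has general three-point constants [3], disk two-point functions [6, 11], and sphere four-point functions [17, 24]. Jin, Sun and Wu [11] cut along a CLE loop and use a spectral resolution that they explicitly treat as formal, the main obstacle being that the Shapovalov form is indefinite. To our knowledge, no bootstrap formula with four or more bulk points has been proved for general $\kappa$ or for percolation.

### 1.2 The N-point functions

Let $N\ge4$, $z_1=0$, $z_{N-1}=1$ and $z_N=\infty$. Unless stated otherwise, $j$ runs over $2,\dots,N-2$. Let $K_j$ be the number of loops separating $\{z_1,\dots,z_j\}$ from $\{z_{j+1},\dots,z_N\}$. Fix integers

$$k_j\ge1\ \text{ if }\kappa\le4,\qquad k_j\ge2\ \text{ if }\kappa>4.\tag{2}$$

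We also record how these loops wind around the marked points. The modular function

$$\lambda(q)=16q\prod_{n\ge1}\Big(\frac{1+q^{2n}}{1+q^{2n-1}}\Big)^8$$

is the covering $\mathbb D\setminus\{0\}\to\mathbb C\setminus\{0,1\}$ associated with a small loop around $0$. Hence every simply connected $D\subset\mathbb C\setminus\{1\}$ containing $0$ carries a unique inverse branch $q_D:D\to\mathbb D$ with $q_D(0)=0$.

Let $D^*$ be the component containing $0$ of the complement of the outermost loop separating $0$ from $\{1,\infty\}$. If $K_j=k_j$ for all $j$, then (2) implies $z_j\in D^*$, and we put $Q_j=q_{D^*}(z_j)$. For $N=4$, $Q_2$ labels the homotopy class of the separating loops. With $z_j=\lambda(q_j)$, define

$$Z_{\mathbf k}(\mathbf q)=\mathbb E\Big[\prod_{i=1}^NR_i^{-2\Delta_i}\,;\ K_j=k_j,\ Q_j=q_j\text{ for all }j\Big].$$

Summing over $q_j\in\lambda^{-1}(z_j)$ removes the condition on the $Q_j$.

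**Conformal blocks.** Let $V_h$ be the Virasoro Verma module of central charge $c$, with highest weight vector $\mathbf e$ of weight $h$. By the Kac formula it is irreducible for $h<(c-1)/24$, in particular for $h\le-\frac12$. Put $h_1=\Delta_1$ and $h_{N-1}=\Delta_N$, and let $\mathbf h=(h_j)$ range over

$$\mathcal H=\{\mathbf h:\ h_j\in\Delta_1+\dots+\Delta_j+\mathbb Z,\ \ h_j\le-\tfrac12\}.$$

The chiral vertex operators $Y_j(z)$ from $V_{h_{j-1}}$ to $V_{h_j}$ are the formal series defined by

$$[L_n,Y_j(z)]=\big(z^{n+1}\partial_z+(n+1)\Delta_jz^n\big)Y_j(z),\qquad Y_j(z)\mathbf e=z^{h_j-h_{j-1}-\Delta_j}(\mathbf e+O(z)).$$

Define a functional $\ell$ on $V_{h_{N-2}}$ by $\ell(\mathbf e)=1$ and $\ell((L_{-n}-L_0)v)=(n\Delta_{N-1}-\Delta_N)\ell(v)$ for $n\ge1$. The usual linear-channel block is

$$\mathcal F_{\mathbf h}=\ell\big(Y_{N-2}(z_{N-2})\cdots Y_2(z_2)\mathbf e\big).$$

It is a Laurent monomial times a formal power series in the ratios $z_j/z_{j+1}$. Let $\mathcal F_{\mathbf h}[\mathbf a]$ be the coefficient of $\prod_jq_j^{-1-a_j}$ in $\mathcal F_{\mathbf h}(\lambda(\mathbf q))\prod_j\lambda'(q_j)^{\Delta_j}$. This real number is obtained by finite linear algebra. Finally, put

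$$m(h)=\frac{\cos(2\pi\beta P(0))}{\cos(2\pi\beta P(h))},$$

$$\rho_{\mathbf k}(\mathbf h)=\prod_{i=1}^NC_2(\Delta_i)^{1/2}\prod_{j=2}^{N-1}\omega(h_{j-1},\Delta_j,h_j)\prod_{j=2}^{N-2}m'(h_j)\,m(h_j)^{k_j-1}.$$

**Theorem 1.** *Let $\kappa\in(8/3,8)$, $N\ge4$ and $\Delta_1,\dots,\Delta_N\le0$, and assume (2). For all integers $a_j,b_j\ge0$,*

$$\int_{\mathbb D^{N-3}}Z_{\mathbf k}(\mathbf q)\prod_j|\lambda'(q_j)|^{2\Delta_j}\,q_j^{a_j}\bar q_j^{\,b_j}\,\frac{d^2q_j}\pi=\sum_{\mathbf h\in\mathcal H}\rho_{\mathbf k}(\mathbf h)\,\mathcal F_{\mathbf h}[\mathbf a]\,\mathcal F_{\mathbf h}[\mathbf b].\tag{3}$$

*Both sides converge absolutely. The function $\mathcal Z=Z_{\mathbf k}\prod_j|\lambda'(q_j)|^{2\Delta_j}$ is recovered, at every configuration $\mathbf q^0$ of distinct points, by*

$$\mathcal Z(\mathbf q^0)=\lim_{M\to\infty}\int_{\mathbb D^{N-3}}\mathcal Z(\mathbf q)\prod_j\frac{M+1}4\Big(1-\frac{|q_j-q_j^0|^2}4\Big)^M\frac{d^2q_j}\pi,\tag{4}$$

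*where each integral is a finite linear combination of the series (3).*

The $R_i$ are bounded, so the range $\Delta_i\le0$ determines their joint law on each of these events. For $N=4$ and $\kappa\le4$, taking $\Delta_i=0$ and permuting the points gives the complete law of the number and homotopy class of the loops that split four points into two pairs.

### 1.3 Percolation

Let $\kappa=6$, so that $\Delta_*=5/96$. Colour the clusters of $\Gamma$ alternately open and closed, using a fair coin for the overall choice. Each cluster $\mathcal C$ carries its gasket measure $\mathcal M_{\mathcal C}$, the scaling limit of counting measure on a lattice cluster [1, Appendix A; 14; 16].

As in [1], let $P_2$ be the density of $\mathbb E\sum_{\mathcal C\text{ open}}\mathcal M_{\mathcal C}^{\otimes2}$. Let $P_{12|34}$ be the density of

$$\mathbb E\sum_{\mathcal C\ne\mathcal C'\text{ open}}\mathcal M_{\mathcal C}^{\otimes2}\otimes\mathcal M_{\mathcal C'}^{\otimes2}.$$

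This is the continuum connectivity for $z_1\leftrightarrow z_2$, $z_3\leftrightarrow z_4$, $z_1\not\leftrightarrow z_3$. Splitting it according to $Q_2$, write

$$\frac{P_{12|34}(0,z,1,\infty)}{P_2(0,1)^2}=\sum_{q\in\lambda^{-1}(z)}\mathcal P(q).$$

**Theorem 2.** *Take the four-point blocks with $c=0$ and all $\Delta_i=5/96$. For all integers $a,b\ge0$,*

$$\int_{\mathbb D}\mathcal P(q)\,|\lambda'(q)|^{5/48}q^a\bar q^{\,b}\,\frac{d^2q}\pi=\sum_{h\in\frac5{48}-\{1,2,\dots\}}\omega\big(\tfrac5{96},\tfrac5{96},h\big)^2\,\frac{2m(h)m'(h)}{1-m(h)^2}\,\mathcal F_h[a]\,\mathcal F_h[b].$$

*Both sides converge absolutely, and these identities determine $\mathcal P$ almost everywhere.*

### 1.4 Scope and method

For $N=4$, (3) is what one obtains by integrating the formal bootstrap expression $\frac1{2\pi i}\int\rho_k(h)\mathcal F_h(z)\mathcal F_h(\bar z)\,dh$ term by term against monomials. We do not prove that this contour integral converges. We claim no priority for the four-point expression as a prediction, and we have not matched it with the formula of [24].

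We do not treat the values of $k_j$ excluded by (2), which include four points in one cluster. Nor do we treat the branching channels that appear for $N\ge6$.

The idea is to integrate against $|\phi|^2$ with $\phi$ holomorphic. A Taylor series in the unit disk then replaces the spectral resolution. All the terms that must be rearranged turn out to be nonnegative, although the Shapovalov form is indefinite.

The Virasoro action on the SLE loop measure is due to Baverez–Jego [4] and Gordina–Qian–Wang [9]. The strategy of cutting along a loop and combining Ward identities with (1) appears in [11].

## 2. Inputs

Let $\mu$ be the intensity measure of the loops of $\Gamma$ that separate $0$ from $\infty$. For such a loop $\eta$, let $D$ be the complementary component containing $0$. Let $f:\mathbb D\to D$ be conformal with $f(0)=0$ and $f'(0)=r>0$, and put $g=f^{-1}$. Let $r_\infty$ be the conformal radius of $\eta$ seen from $\infty$.

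By Koebe's theorems, $r\le4|z|$ for $z\notin D$, and $rr_\infty\le16$. Also, each Taylor coefficient of $g(rz)$ is bounded uniformly in $\eta$.

Besides (1), we use three known results.

**(M) Markov property** [2, 10, 12]. The law of $\Gamma$ is Möbius invariant. Given a loop chosen from counting measure on $\Gamma$, the other loops form independent nested CLEs in its complementary components.

**(S) One-point function** [18]. If $R$ is the conformal radius of the outermost loop around $0$ of a CLE in $\mathbb D$, then $\mathbb E R^{-2h}=m(h)$ for $h<\Delta_*$. In particular $m,m'>0$ there.

**(R) Conformal restriction.** The loop intensity of $\Gamma$ is a multiple of Zhan's $\mathrm{SLE}_\kappa$ loop measure [2, Theorem 1.1]. Restrict this measure to loops in a domain $U$ and weight it by $\exp(\frac c2\Lambda^*(\eta,U^c))$, where $\Lambda^*$ is the normalized Brownian loop measure in the convention of [9]. The resulting family of measures is conformally invariant, for all $\kappa<8$ [21, Section 5].

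We apply (R) to the flow $\varphi_t$ of a vector field

$$x(z)=\epsilon z^{1-n}\quad\text{or}\quad x(z)=\epsilon(z^{1-n}-z),\qquad n\ge1,\ \epsilon\in\mathbb C.\tag{5}$$

Let $U$ be the complement in the sphere of a small closed disk around $0$. For small $|t|$, $\varphi_t$ is univalent on $U$ and extends to an isotopy of the sphere that is the identity near $0$. The variation formula of [9, Proposition 3.1], which builds on [20], gives

$$\partial_t\big|_{t=0}\Lambda^*(\varphi_t\eta,\varphi_t(U)^c)=\tfrac13\operatorname{Re}\operatorname{Res}_0(x\,Sg),$$

where $S$ is the Schwarzian derivative. For $\kappa>4$ we apply this to $\partial D$, which is a Jordan curve by SLE duality [2]. This is legitimate because a Brownian loop meeting $U^c\subset D$ hits $\eta$ exactly when it hits $\partial D$.

Consequently, for $\Psi$ supported in $\{r\ge\delta\}$ and $|t|$ small depending on $\delta$ and $x$,

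$$\int\Psi\,d\mu=\int\Psi(\varphi_t\eta)J_t\,d\mu,\qquad J_t=\exp\Big(-\frac c6\int_0^t\operatorname{Re}\operatorname{Res}_0(x\,Sg_{\varphi_s\eta})\,ds\Big).\tag{6}$$

## 3. Descendants as functions of the loop

For $x=\sum x_kz^{k+1}$ write $T[x]=\sum x_kL_k$. Germs $g$ with $g(0)=0$ and $g'(0)>0$ act on $V_h$ by the standard coordinate-change operators $\mathsf R_g$ [5, 8]. A dilation by $s$ acts as $s^{L_0}$, and the time-one flow of a formal vector field $\zeta=O(z^2)$ acts as $e^{T[\zeta]}$. These operators satisfy $\mathsf R_{g_1\circ g_2}=\mathsf R_{g_1}\mathsf R_{g_2}$ and

$$\mathsf R_gT[x]\mathsf R_g^{-1}=T[g_*x]+\tfrac c{12}\operatorname{Res}_0(x\,Sg),\qquad g_*x=(xg')\circ g^{-1}.\tag{7}$$

Let $\langle\cdot,\cdot\rangle$ be the Hermitian Shapovalov form. It is linear in its first argument, with $L_n^*=L_{-n}$ and $\langle\mathbf e,\mathbf e\rangle=1$. For $v,v'\in V_h$ define a function of the loop by

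$$\Phi(v,v')=\langle\mathsf R_gv,\mathsf R_gv'\rangle.$$

Then $\Phi(\mathbf e,\mathbf e)=r^{-2h}$. If $v,v'$ have levels $l,l'$, factoring out the dilation gives

$$|\Phi(v,v')|\lesssim r^{-2h-l-l'},\tag{8}$$

uniformly in $\eta$.

**Lemma 3.** *For $x$ as in (5),*

$$\partial_t\big|_{t=0}\big[J_t\,\Phi(v,v')(\varphi_t\eta)\big]=-\Phi(T[x]v,v')-\Phi(v,T[x]v').$$

*Moreover $|\dot r|/r\lesssim1+r^{-n}$, where the dot denotes $\partial_t|_{t=0}$.*

*Proof.* Choose a smooth function $\chi$ that vanishes near $0$ and equals $1$ outside a compact subset of $D$. Let $\tilde\varphi_t$ be the flow of $\chi x$, and put $g_t=g_{\varphi_t\eta}$. Then $g_t\circ\tilde\varphi_t\circ f$ is a normalized quasiconformal self-map of $\mathbb D$. It is conformal near $0$ and near $\partial\mathbb D$, and its Beltrami coefficient is smooth in $t$.

By reflection and the Ahlfors–Bers theorem, this map is differentiable in $t$. Its derivative $\dot g\circ f+(\chi\circ f)\,g_*x$ is tangent to $\partial\mathbb D$. Hence $\xi=\dot g\circ f+g_*x$ is meromorphic in $\mathbb D$, has no pole except at $0$, and is tangent to the circle. By reflection it is a finite sum $\sum\xi_ku^{k+1}$ with $\xi_{-k}=-\bar\xi_k$. Therefore $T[\xi]$ is skew-Hermitian.

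By (7),

$$\dot{\mathsf R}_g=T[\dot g\circ f]\,\mathsf R_g=T[\xi]\mathsf R_g-\mathsf R_gT[x]+\tfrac c{12}\operatorname{Res}_0(x\,Sg)\,\mathsf R_g.$$

Insert this in both arguments of the form. The terms containing $T[\xi]$ cancel each other, and the Schwarzian terms cancel $\dot J$. This proves the identity.

Since $\operatorname{Re}\xi_0=0$, we also have $\dot r/r=\operatorname{Re}\operatorname{Res}_0(xg'^2/g^2)$. This gives the bound. ∎

The next lemma justifies integration by parts. Let $\nu$ be a measure on loops with $r\le16$, possibly decorated by marked points that move with the flow. Let $\mathsf U_t\Psi=(\Psi\circ\varphi_t)J_tI_t$, where $I_t$ is a positive multiplicative cocycle. Suppose that $\int\mathsf U_t\Psi\,d\nu=\int\Psi\,d\nu$ whenever $\Psi$ is supported in $\{r\ge\delta\}$ and $|t|$ is small depending on $\delta$.

**Lemma 4.** *Suppose $\mathsf U_t\Psi$ is pointwise $C^1$ in $t$, with derivative $\mathsf X\Psi$ at $t=0$. If $r^{-n}\Psi$ and $\mathsf X\Psi$ are $\nu$-integrable, then $\int\mathsf X\Psi\,d\nu=0$.*

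*Proof.* If $\Psi$ is supported in $\{r\ge\delta\}$, integrate the identity $\mathsf U_t\Psi-\Psi=\int_0^t\mathsf U_s\mathsf X\Psi\,ds$. Fubini's theorem gives $0=t\int\mathsf X\Psi\,d\nu$.

In general, multiply $\Psi$ by a smooth function of $r/\delta$ that vanishes for $r\le\delta$ and equals $1$ for $r\ge2\delta$. By Lemma 3, the extra term in the derivative is $O(r^{-n}|\Psi|1_{r\le2\delta})$. Let $\delta\to0$ and use dominated convergence. ∎

The $C^1$ hypothesis holds for $\Phi(v,v')$, because Lemma 3 applies at every time along the flow and its right side is continuous in $t$.

## 4. Normalization and positivity

Let $\mu^\sharp$ be the restriction of $\mu$ to $\{0\le\log r_\infty\le1\}$. It is finite, since the successive values of $\log r_\infty$ form a renewal sequence. If $\Psi(\eta,z)\ge0$ is invariant under simultaneous complex dilations, then the dilation invariance of $\mu$ gives

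$$\int\Psi(\eta,1)\,d\mu=\frac1{2\pi}\iint\Psi(\eta,z)\,\frac{d^2z}{|z|^2}\,d\mu^\sharp.\tag{9}$$

Put $\theta(h)=\int(rr_\infty)^{-2h}d\mu^\sharp$. This is the electrical thickness moment of [2]. We need it in the following normalization.

**Lemma 5.** *For $h\le0$, $\theta(h)=2C_2(h)/m'(h)$.*

*Proof.* Take $h'=h-\delta<h$ and set

$$I=\int r^{-2h'}r_\infty^{-2h}\,1\{\eta\text{ separates }0\text{ from }1\}\,d\mu.$$

Let $O(\eta)$ be the set of points that $\eta$ separates from $0$. By (9),

$$I=\frac1{2\pi}\int(rr_\infty)^{-2h}\int_{O(\eta)}\Big(\frac r{|z|}\Big)^{2\delta}\frac{d^2z}{|z|^2}\,d\mu^\sharp.$$

We have $\{|z|>4/r_\infty\}\subset O(\eta)\subset\{|z|\ge r/4\}$. Hence $I<\infty$, and $2\delta I\to\theta(h)$ as $\delta\to0$.

List the loops separating $0$ from $\infty$ as $(\eta^i)_{i\in\mathbb Z}$, in order from $0$ to $\infty$, so that $\eta^i$ separates $0$ from $1$ exactly when $i\le0$. Consider

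$$\Sigma=\mathbb E\sum_{i\le0}r(\eta^i)^{-2h'}\,r_\infty(\eta^{i+1})^{-2h}.$$

Applying (M) and (S) at $\eta^i$ gives $\Sigma=m(h)I$. On the other hand, the term $i=0$ equals $C(h',0,h)$, and applying (M) and (S) at $\eta^{i+1}$ shows that the other terms sum to $m(h')I$. Thus $(m(h)-m(h'))I=C(h',0,h)$. Let $\delta\to0$. ∎

Now fix real $\Delta_1,\Delta_2$. Put

$$\mathcal L=\{h\in\Delta_1+\Delta_2+\mathbb Z:\ h\le-\tfrac12\},\qquad s(h)=\Delta_1+\Delta_2-1-h\in\mathbb Z.$$

For $h_2=h\in\mathcal L$ write

$$\psi_h(z)=Y_2(z)\mathbf e=\sum_{l\ge0}v_l(h)\,z^{l-1-s(h)},$$

where $v_l(h)\in V_h$ has level $l$ and $v_0=\mathbf e$. Exponentiating the commutation relations for $L_n$, $n\ge0$, gives

$$\mathsf R_g\psi_h(z)=g'(0)^{\Delta_1}g'(z)^{\Delta_2}\psi_h(g(z)).\tag{10}$$

Let $\phi$ be holomorphic on $D\setminus\{0\}$, with a Laurent series at $0$ involving only the powers $z^{s(h)}$, $h\in\mathcal L$. Define numbers $y_h$ and vectors $W_h\in V_h$ by

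$$r^{-\Delta_1}f'(u)^{1-\Delta_2}\phi(f(u))=\sum_{h\in\mathcal L}y_hu^{s(h)},\qquad W_h=\operatorname{Res}_{z=0}\phi(z)\psi_h(z).$$

The first series converges on the whole punctured disk. The residue is a finite sum.

By (10) and the substitution $z=f(u)$, we have $\mathsf R_gW_h=\sum_{H\ge h}y_H\,v_{H-h}(h)$, where $H$ runs over $\mathcal L$. Different levels are orthogonal, so

$$\Phi(W_h,W_h)=\sum_{H\ge h}\langle v_{H-h}(h),v_{H-h}(h)\rangle\,|y_H|^2.$$

This system is triangular, with finite rows and unit diagonal. Inverting it gives

$$|y_h|^2=\sum_{H\ge h}\gamma(h,H)\,\Phi(W_H,W_H),\tag{11}$$

with real coefficients $\gamma(h,H)$ that depend on neither $\phi$ nor $\eta$. (By [6], they are coefficients of blocks of central charge $26-c$. We do not need this.)

An *interior weight* is a function $A(D;z)\ge0$, vanishing for $z\notin D$, of the form

$$A(D;f(u))=r^{-2\Delta_1}|f'(u)|^{-2\Delta_2}F(|u|).$$

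Put $\hat A(h)=\int A(D;1)\,r_\infty^{-2h}\,d\mu$. Parseval's identity on circles gives, in $[0,\infty]$,

$$\int_DA(D;z)|\phi(z)|^2d^2z=\sum_{h\in\mathcal L}w(h)|y_h|^2,\qquad w(h)=\int_{\mathbb D}F(|u|)|u|^{2s(h)}d^2u.\tag{12}$$

**Lemma 6.** *We have $\gamma(h,H)\ge0$. For every interior weight and every $H\in\mathcal L$,*

$$\sum_{h\le H}w(h)\gamma(h,H)=\pi\,\frac{\hat A(H)\,m'(H)}{C_2(H)}.$$

*Proof.* Take $\phi=z^{s(H)}$ and $\nu=r_\infty^{-2H}\mu^\sharp$. Then $W_h=v_{H-h}(h)$ for $h\le H$, and $W_h=0$ for $h>H$.

The flow of $\epsilon z^{1-n}$ preserves $r_\infty$. So by (6), Lemma 4 applies to $\nu$ with $I_t=1$. Let $v,v'\in V_h$ have levels $H-h-n$ and $H-h$. The integrability conditions for $\Psi=\Phi(v,v')$ follow from (8), since $H<0$ and $r\le16$. Lemmas 3 and 4 give

$$\epsilon\int\Phi(L_{-n}v,v')\,d\nu+\bar\epsilon\int\Phi(v,L_{-n}v')\,d\nu=0.$$

As $\epsilon$ is arbitrary, both integrals vanish. Every vector of positive level is a sum of vectors $L_{-n}v$. Therefore $\int\Phi(W_h,W_h)\,d\nu$ is zero for $h\ne H$, and it equals $\theta(H)$ for $h=H$.

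Integrating (11) now gives

$$\gamma(h,H)\,\theta(H)=\int|y_h|^2\,d\nu\ge0.$$

Multiply by $w(h)$ and sum over $h$. By (12) and (9),

$$\theta(H)\sum_hw(h)\gamma(h,H)=\iint A(D;z)\,r_\infty^{-2H}|z|^{2s(H)}\,d^2z\,d\mu^\sharp=2\pi\hat A(H).$$

Lemma 5 finishes the proof. ∎

## 5. Gluing along one loop

Regard $\mathbb D\setminus\{0\}$ as spread over the $z$-plane by $z=\lambda(q)$. Thus $d^2z=|\lambda'(q)|^2d^2q$ and $\partial_z=\lambda'(q)^{-1}\partial_q$.

**Test functions.** For an integer $p\ge0$, let $\mathcal T_p$ be the span of products $\prod_j\phi_j(q_j)$, where each $\phi_j$ is holomorphic on $\mathbb D\setminus\{0\}$ and

$$|\phi_j(q)|\lesssim|\lambda'(q)|^{\Delta_j-1}(1+|z|^{-1})^{p_j},\qquad p_j\in\mathbb Z_{\ge0},\quad\sum p_j\le p.\tag{13}$$

We use the same notation for functions of $\mathbf q'=(q_3,\dots,q_{N-2})$. When there are no variables, $\mathcal T_p=\mathbb C$.

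Near $q=0$, each $\phi_j$ is a Laurent series in $z$. We write $\operatorname{Res}$ for the coefficient of $\prod_jz_j^{-1}$. Only finitely many terms contribute to $\operatorname{Res}(\phi\mathcal F_{\mathbf h})$, since both factors are monomials times power series in the ratios $z_j/z_{j+1}$.

Put $x_n(z)=z^{1-n}-z$ and

$$\mathcal D_n=\sum_{j=3}^{N-2}\big(x_n(z_j)\partial_{z_j}+(1-\Delta_j)x_n'(z_j)\big)+n\Delta_{N-1}-\Delta_N.$$

Then $\mathcal D_n\mathcal T_p\subset\mathcal T_{p+n}$. To see this, let $\sigma=\min(|z|,|z-1|)$. Each branch of $\lambda^{-1}$ is univalent on the disk of radius $\sigma$ about $z$. By Koebe distortion, the right side of (13) varies by a bounded factor on the disk of radius $\sigma/2$. So by Cauchy's estimate, differentiation costs a factor $O(1/\sigma)$. Finally, $|x_n|/\sigma+|x_n'|\lesssim(1+|z|^{-1})^n$.

**Exterior weights.** The flow of $\epsilon x_n$ fixes $1$ and $\infty$, and it lifts to the variables $q_j$. An *exterior weight* is a function $B(\eta;\mathbf q')\ge0$ with three properties:

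1. It vanishes unless $\eta$ separates $0$ from $z_3,\dots,z_N$.
2. For these flows, $B(\varphi_t\eta;\varphi_t\mathbf q')\prod_{i=3}^N|\varphi_t'(z_i)|^{2\Delta_i}=B(\eta;\mathbf q')$.
3. Writing $\hat B(h;\mathbf q')=\int B\,r^{-2h}d\mu$, we have $\int\hat B(0;\mathbf q')\prod_{j=3}^{N-2}|\lambda'(q_j)|^{2\Delta_j}d^2q_j<\infty$.

Given an interior weight $A$ and an exterior weight $B$, set

$$Z(\mathbf q)=\int B(\eta;\mathbf q')\,A(D;z_2)\,1\{q_D(z_2)=q_2\}\,d\mu.\tag{14}$$

Let $\mathcal F'$ denote the $(N-1)$-point block with external weights $h_2,\Delta_3,\dots,\Delta_N$ and internal weights $h_3,\dots,h_{N-2}$. For $N=4$ it equals $1$.

**Proposition 7.** *Let $\phi\in\mathcal T_p$, and suppose $h_0:=\Delta_1+\Delta_2+p-1\le-\frac12$. There are functions $\phi_h(\mathbf q')$, $h\in\mathcal L$, with $\phi_h\in\mathcal T_{h_0-h}$ for $h\le h_0$ and $\phi_h=0$ otherwise, such that*

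$$\operatorname{Res}(\phi\mathcal F_{\mathbf h})=\operatorname{Res}(\phi_{h_2}\mathcal F'),\tag{15}$$

*and, in $[0,\infty]$,*

$$\int Z|\phi|^2d^2\mathbf z=\pi\sum_{h\in\mathcal L}\frac{\hat A(h)m'(h)}{C_2(h)}\int\hat B(h;\mathbf q')\,|\phi_h|^2\,d^2\mathbf z'.\tag{16}$$

*Proof.* **Step 1: the Ward identity.** Let $\nu=B\,d\mu\,d^2\mathbf z'$. Fix $h\in\mathcal L$. Let $\mathcal W_p$ be the span of the $V_h$-valued functions $v\otimes\alpha$, where $v$ has level $l\le p$ and $\alpha\in\mathcal T_{p-l}$ is a function of $\mathbf q'$.

On the support of $\nu$ we have $r\le4$ and $r\le4|z_j|$ for $j\ge3$. So for $W\in\mathcal W_p$ and $W'\in\mathcal W_{p'}$, (8) and (13) give

$$|\Phi(W,W')|\lesssim r^{-2h-p-p'}\prod_{j=3}^{N-2}|\lambda'(q_j)|^{2\Delta_j-2}.$$

By property 3, the right side is $\nu$-integrable whenever $2h+p+p'\le0$. In that case put $\mathcal E(W,W')=\int\Phi(W,W')\,d\nu$.

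For the flow of $\epsilon x_n$ we have $\varphi_t'(1)=e^{-n\epsilon t}$ and $\varphi_t'(\infty)=e^{\epsilon t}$. By (6) and property 2, Lemma 4 applies with

$$I_t=|e^{\epsilon t}|^{2n\Delta_{N-1}-2\Delta_N}\prod_{j=3}^{N-2}|\varphi_t'(z_j)|^{2-2\Delta_j}.$$

Put $\mathcal N_n=L_{-n}-L_0-\mathcal D_n$, which maps $\mathcal W_p$ to $\mathcal W_{p+n}$. Lemma 3 gives

$$\mathsf X\Phi(W,W')=-\epsilon\,\Phi(\mathcal N_nW,W')-\bar\epsilon\,\Phi(W,\mathcal N_nW').$$

Since $\epsilon$ is arbitrary, Lemma 4 yields

$$\mathcal E(\mathcal N_nW,W')=\mathcal E(W,\mathcal N_nW')=0\qquad\text{if }2h+p+p'+n\le0.\tag{17}$$

**Step 2: reduction to the highest weight vector.** Apply the construction of Section 4 to $z\mapsto\phi(q_D(z),\mathbf q')$. The vectors $W_h$ depend only on the germ at $0$, so they do not depend on $\eta$.

If the factor of $\phi$ in $q_2$ has a pole of order at most $p_2$, then $v_l(h)$ occurs in $W_h$ only for $l\le s(h)+p_2$. Hence $W_h\in\mathcal W_{h_0-h}$ for $h\le h_0$, and $W_h=0$ otherwise.

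In $W_h$, replace a term $L_{-n}v\otimes\alpha$ by $L_0v\otimes\alpha+v\otimes\mathcal D_n\alpha$. This lowers its level, stays within $\mathcal W_{h_0-h}$, and changes $W_h$ by an element of $\mathcal N_n\mathcal W_{h_0-h-n}$. After finitely many steps we reach a vector $\mathbf e\otimes\phi_h$ with $\phi_h\in\mathcal T_{h_0-h}$. Since $h_0<0$, (17) applies at each step, and

$$\mathcal E(W_h,W_h)=\int\hat B(h;\mathbf q')\,|\phi_h|^2\,d^2\mathbf z'\ \ge0.\tag{18}$$

The same reduction computes the block. Let $\ell'(v)=\ell(Y_{N-2}\cdots Y_3v)$, so that $\mathcal F'=\ell'(\mathbf e)$ and $\mathcal F_{\mathbf h}=\ell'(\psi_{h_2}(z_2))$. Commuting $L_{-n}-L_0$ to the left gives

$$\ell'((L_{-n}-L_0)v)=\Big(n\Delta_{N-1}-\Delta_N-\sum_{j=3}^{N-2}\big(x_n(z_j)\partial_{z_j}+\Delta_jx_n'(z_j)\big)\Big)\ell'(v).$$

Residues of derivatives vanish. So the functional $v\otimes\alpha\mapsto\operatorname{Res}(\alpha\,\ell'(v))$ vanishes on the image of $\mathcal N_n$. Evaluating it on $W_{h_2}$ proves (15).

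**Step 3: summation.** By (14), (12) and (11),

$$\int Z|\phi|^2d^2\mathbf z=\sum_hw(h)\int|y_h|^2d\nu=\sum_h\sum_{H\ge h}w(h)\,\gamma(h,H)\,\mathcal E(W_H,W_H).$$

Every factor is nonnegative, by Lemma 6 and (18). We may therefore sum over $h$ first. Lemma 6 then gives (16). ∎

## 6. Proof of Theorem 1

**A bound.** We have $R_1,R_{N-1},R_N\le4$ and $R_1\le4|z_j|$. The component of $\hat{\mathbb C}\setminus\eta_j$ containing $z_j$ is simply connected and avoids $0,1,\infty$. The branch of $\lambda^{-1}$ with $z_j\mapsto q_j$ maps it into $\mathbb D$, so the Schwarz–Pick lemma gives $R_j\le|\lambda'(q_j)|$.

It follows that $\mathcal Z$ is bounded when all $\Delta_i\le0$. It also follows that $\int Z_{\mathbf k}|\phi|^2d^2\mathbf z<\infty$ whenever $\phi\in\mathcal T_p$ and $\Delta_1+p\le0$.

**Induction.** We prove that, for all such weights and test functions,

$$\int Z_{\mathbf k}|\phi|^2d^2\mathbf z=\pi^{N-3}\sum_{\mathbf h\in\mathcal H}\rho_{\mathbf k}(\mathbf h)\,|\operatorname{Res}(\phi\mathcal F_{\mathbf h})|^2.\tag{19}$$

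For $N=3$ there is no integral and no sum, and (19) is (1).

Let $N\ge4$. Write $Z'(h;\mathbf q')$ for the $(N-1)$-point function at $0,z_3,\dots,z_N$, with weights $h,\Delta_3,\dots,\Delta_N$ and loop numbers $k_3,\dots,k_{N-2}$. Cut along the outermost loop $\eta$ separating $0$ from $z_3,\dots,z_N$.

If $K_2=k_2$, then $\eta$ is the last of the $k_2$ loops separating $\{0,z_2\}$ from the other points, and $z_2\in D$. This is clear for simple loops. For $\kappa>4$, the previous loop exists by (2), surrounds both points, and lies in a single complementary component of $\eta$.

When $z_2\in D$, loops outside $D$ do not separate $0$ from $z_2$, and loops inside $D$ do not separate any two of $z_3,\dots,z_N$. Thus deleting $z_2$ does not change the quantities $R_i$, $K_i$, $Q_i$ with $i\ge3$.

By (M), $Z_{\mathbf k}$ therefore has the form (14), with the following weights.

- $A(D;z)$ is the expectation of $R_1^{-2\Delta_1}R_2^{-2\Delta_2}$ for a CLE in $D$ with marked points $0,z$, on the event that exactly $k_2-1$ loops surround both points.
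- $B(\eta;\mathbf q')$ is the expectation of $\prod_{i\ge3}R_i^{-2\Delta_i}$ for independent CLEs in the other components. It is taken on the event that $\eta$ is the outermost loop separating $0$ from $z_3,\dots,z_N$, and that $K_j=k_j$ and $Q_j=q_j$ for $j\ge3$.

Conformal invariance of CLE shows that $A$ is an interior weight. It also gives property 2 for $B$: the map $\varphi_t$ is conformal near $\hat{\mathbb C}\setminus D$, and the $Q_j$ move continuously along the isotopy, so they follow the lifted flow. By definition $\hat B(h;\mathbf q')=Z'(h;\mathbf q')$, so the bound above gives property 3.

In $\hat A(h)$, exactly one loop of $\Gamma$ contributes. It is the $k_2$-th loop separating $\{0,1\}$ from $\infty$, counted from $\{0,1\}$. Applying (M) and (S) to the $k_2-1$ steps after the first such loop gives

$$\hat A(h)=C(\Delta_1,\Delta_2,h)\,m(h)^{k_2-1}.$$

Since $h_0\le-1$, Proposition 7 applies and gives

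$$\int Z_{\mathbf k}|\phi|^2d^2\mathbf z=\pi\sum_{h\in\mathcal L}\frac{C(\Delta_1,\Delta_2,h)}{C_2(h)}\,m'(h)m(h)^{k_2-1}\int Z'(h;\mathbf q')|\phi_h|^2d^2\mathbf z'.$$

The induction hypothesis applies to each term, because $\phi_h\in\mathcal T_{h_0-h}$ and $h+(h_0-h)\le0$. Using (15) and (1), we obtain (19).

**Conclusion.** Take $\phi_{\mathbf a}=\prod_jq_j^{a_j}\lambda'(q_j)^{\Delta_j-1}\in\mathcal T_0$. Changing variables in the residue gives $\operatorname{Res}(\phi_{\mathbf a}\mathcal F_{\mathbf h})=\mathcal F_{\mathbf h}[\mathbf a]$. Both sides of (19) are finite, so polarization gives (3). Cauchy–Schwarz gives absolute convergence.

Moving $z_j$ within its component of $\hat{\mathbb C}\setminus\eta_j$ changes neither the loops $\eta_i$ nor the numbers $K_i$, and it moves $R_j$ and $Q_j$ continuously. By dominated convergence, $\mathcal Z$ is continuous at configurations of distinct points. It is also bounded. The kernels in (4) form an approximate identity, so (4) follows. ∎

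## 7. Proof of Theorem 2

We use two more sets of known facts.

**(G) Gasket measures** [1, Appendix A; 14; 16]. These measures are determined by the loops, are conformally covariant with exponent $2-2\Delta_*$, and are limits of normalized lattice counting measures. We normalize them so that the outermost gasket in a domain $V$ has intensity $\mathrm{CR}(z,V)^{-2\Delta_*}d^2z$. They respect the Markov property. That is, after revealing the outermost loops that meet a fixed line, the remaining components carry independent CLEs, and the gasket measure restricts to the gasket measure of each.

**(A) Arm estimates** [13, 19]. In the scaling limit, the probability of one arm from scale $s$ to scale $1$ is $\asymp s^{5/48}$. For two arms of different colours it is $s^{1/4+o(1)}$, and for one arm in a half-plane it is $s^{1/3+o(1)}$. We also use quasi-multiplicativity and the independence of percolation in disjoint regions.

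If two lattice points lie in one cluster, there are arms in disjoint disks around them. By (A) and Fatou's lemma, the two-point measures in a domain therefore have densities, locally bounded by a constant times $|z_1-z_2|^{-5/24}$. We choose conformally covariant versions of these densities.

This bound also gives each gasket measure locally finite $s$-energy for $s<43/24$. Since the loops have dimension $7/4<43/24$, the measures do not charge loops.

**Step 1: a mixed three-point function.** Given a loop $\eta$, consider the conditional two-point density of the cluster adjacent to $\eta$ on the side away from $\infty$. Multiply it by $r_\infty^{-2h}$ and integrate against the loop intensity of $\Gamma$. By covariance the result is $G(h)|z_1-z_2|^{2h-4\Delta_*}$ for some $G(h)$, and $G(0)=2P_2(0,1)$.

We claim that, for $h<\Delta_*$,

$$G(h)\le\lim_{\Delta\uparrow\Delta_*}\frac{C(\Delta,\Delta,h)}{m(\Delta)^2},\qquad\text{with equality if }h\le0.\tag{20}$$

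By (1), the limit is finite and positive.

Fix a line and points $z_1,z_2$ on opposite sides of it, and put $z_3=\infty$. Inside $\eta$, reveal the outermost loops that meet the line. Suppose that neither point is surrounded by a revealed loop, and let $V_1,V_2$ be their remaining components. This happens exactly when $\eta=\eta_3$ and the event $E=\{\eta_1\text{ and }\eta_2\text{ miss the line}\}$ occurs. By (G), for almost all $z_1,z_2$,

$$G(h)|z_1-z_2|^{2h-4\Delta_*}=\mathbb E\Big[1_E\,R_3^{-2h}\prod_{i=1,2}\mathrm{CR}(z_i,V_i)^{-2\Delta_*}\Big].$$

These conformal radii are bounded. By (S) and monotone convergence, the right side equals

$$\lim_{\Delta\uparrow\Delta_*}m(\Delta)^{-2}\,\mathbb E\big[1_E\,(R_1R_2)^{-2\Delta}R_3^{-2h}\big].$$

Dropping $1_E$ gives the inequality in (20).

For $h\le0$, the factor $R_3^{-2h}$ is bounded. If $\eta_1$ meets the line and $R_1\le s$, there are two arms of different colours from scale $s$ around $z_1$. If $R_2\le t$, there is one arm from scale $t$ around $z_2$. By (A),

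$$\mathbb P(\eta_1\text{ meets the line},\ R_1\le s,\ R_2\le t)\lesssim s^{1/5}t^{5/48},$$

and the same holds with the points exchanged. Integrating these bounds gives

$$\mathbb E\big[1_{E^c}(R_1R_2)^{-2\Delta}\big]=O\big((\Delta_*-\Delta)^{-1}\big)=o(m(\Delta)^2).$$

This proves the equality in (20). By (1), for $h\le0$,

$$G(h)=G(0)\,\omega(\Delta_*,\Delta_*,h)\,C_2(h)^{1/2}.\tag{21}$$

**Step 2: cutting.** Two distinct clusters $\mathcal C\ni0,z$ and $\mathcal C'\ni1,\infty$ have the same colour exactly when an even number $k\ge2$ of loops separates them. Cut along the separating loop $\eta$ adjacent to $\mathcal C'$. Since $k\ge2$, the points $0$ and $z$ lie in the same component $D$.

By (M), the density summed over both colours has the form (14), with all $\Delta_i=\Delta_*$ and the following weights.

- $A$ is the two-point density of those clusters of a CLE in $D$ that are surrounded by an odd number of loops.
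- $B$ is the conditional two-point density at $(1,\infty)$ of the cluster adjacent to $\eta$ on the side of $\infty$.

Call this density $Z$. Restricting to open clusters divides it by $2$, so $\mathcal P=2Z/G(0)^2$.

Möbius invariance gives $\hat B=G$, so property 3 follows from (20). By (M) and (S), for $h<0$,

$$\hat A(h)=G(h)\sum_{k=2,4,\dots}m(h)^{k-1}=\frac{G(h)\,m(h)}{1-m(h)^2}.$$

Apply Proposition 7 with $p=0$, so that $h_0=-43/48$. Together with (21), it gives, for $\phi\in\mathcal T_0$,

$$\int\mathcal P\,|\phi|^2d^2z=\pi\sum_{h\in\mathcal L}\omega(\Delta_*,\Delta_*,h)^2\,\frac{2m(h)m'(h)}{1-m(h)^2}\,|\operatorname{Res}(\phi\mathcal F_h)|^2.\tag{22}$$

**Step 3: finiteness.** Suppose $0$ and $u$ lie in a common cluster of $\mathbb D$ other than the boundary cluster. If $u$ is near $\partial\mathbb D$, there is an arm from $u$ to distance $(1-|u|)/2$. There is also a half-plane arm from scale $2(1-|u|)$ to a fixed scale. Since $\frac13-\frac5{48}>\frac15$, (A) and Fatou's lemma give

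$$F(|u|)\lesssim|u|^{-5/24}(1-|u|)^{1/5}.$$

The map $\tilde f=q_D\circ f:\mathbb D\to\mathbb D$ is univalent, with $\tilde f'(0)=r/16$. By Koebe distortion,

$$|\tilde f'(u)|^{1/15}\lesssim r^{1/15}(1-|u|)^{-1/5}.$$

Moreover $\int_{\mathbb D}|\tilde f'|^2\le\pi$, and $\tilde f'$ is uniformly bounded on $\{|u|\le\frac12\}$. Hence, for $\phi\in\mathcal T_0$,

$$\int Z|\phi|^2d^2z\lesssim\int B\,r^{-2\Delta_*}\int_{\mathbb D}F(|u|)\,|\tilde f'(u)|^{2-2\Delta_*}d^2u\,d\mu\lesssim G\big(\Delta_*-\tfrac1{30}\big).$$

This is finite by (20).

We may therefore polarize (22) with the functions $q^a\lambda'(q)^{\Delta_*-1}$. This gives the formula of Theorem 2, with absolute convergence by Cauchy–Schwarz. Finally, a finite measure on $\mathbb D$ is determined by its complex moments, by the Stone–Weierstrass theorem. ∎
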